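\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cc}{\mathfrak c}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\ind}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Lindel\"of powers of function spaces]{A Lindel\"of function space with non-Lindel\"of square in ZFC, using suitable models and the Borsuk--Ulam theorem}
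\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct in ZFC a separable, $\sigma$-compact, one-dimensional space $Z$ such that $C_p(Z)$ is Lindel\"of while $C_p(Z)\times C_p(Z)$ is not even normal. This solves a problem posed by A.~V.~Arhangel'skii in 1978. The same construction gives, for every $n\geq1$, a space $Z$ such that $C_p(Z)^n$ is Lindel\"of and $C_p(Z)^{n+1}$ is not. It also gives a space $Z$ such that all finite powers of $C_p(Z)$ are Lindel\"of and $C_p(Z)^\omega$ is not.
\end{abstract}

\maketitle

\section{Introduction}

Given a Tychonoff space $X$, let $C_p(X)$ be the space of continuous real-valued functions on $X$ with the topology of pointwise convergence. Spaces $X$ for which $C_p(X)$ is Lindel\"of appear throughout the theory of nonseparable Banach spaces. They include all Corson compacta, and hence the dual balls of weakly compactly generated, weakly $\mathcal K$-analytic and Va\v{s}\'ak spaces, see \cite[Chapter IV]{Ark92}. In these cases the Lindel\"of property can be derived from a rich system of retractions, and it holds for the countable power $C_p(X)^\omega$ as well.

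In 1978, A.~V.~Arhangel'skii \cite[\S4.1]{Ark78} asked whether this is a general phenomenon:
\begin{quote}
\emph{If $C_p(X)$ is Lindel\"of, must $C_p(X)\times C_p(X)$ be Lindel\"of? Must $C_p(X)^\omega$ be Lindel\"of?}
\end{quote}
This became one of the best known questions of $C_p$-theory, see \cite{Ark90} and \cite{Pearl}, where it is recorded as a hard open problem. The closest published results known to us are the following two. O.~Okunev and K.~Tamano \cite{OT} found two \emph{different} separable $\sigma$-compact spaces $X$ and $Y$ such that $C_p(X)^\omega$ and $C_p(Y)^\omega$ are Lindel\"of, but $C_p(X)\times C_p(Y)$ is not. In the positive direction, Okunev \cite{Ok11} proved that $C_p(X)$ and its square have the same Lindel\"of number whenever $X$ has covering dimension zero.

We answer Arhangel'skii's questions in the negative, with no additional set-theoretic axioms. By Okunev's theorem, the dimension of our example is the smallest possible.

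\begin{thmx}\label{thm:square}
There exists a separable $\sigma$-compact Tychonoff space $Z$ with $\dim Z=1$ such that $C_p(Z)$ is Lindel\"of and $C_p(Z)\times C_p(Z)$ is not.
\end{thmx}

In fact, the first power in which the Lindel\"of property fails can be prescribed. Theorem~\ref{thm:square} is the case $\kappa=2$ of the following result, where $\cc$ denotes the cardinality of the continuum.

\begin{thmx}\label{thm:main}
Let $\kappa$ be a cardinal with $2\leq\kappa\leq\omega$. Then there exists a separable $\sigma$-compact Tychonoff space $Z$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{it:lind} $C_p(Z)^n$ is Lindel\"of whenever $1\leq n<\kappa$.
\item\label{it:nonlind} $C_p(Z)^\kappa$ contains a closed discrete subset of cardinality $\cc$.
\item\label{it:dim} If $\kappa$ is finite, then $\dim Z=\kappa-1$.
\end{enumerate}
\end{thmx}

Among general topological spaces, examples with such behaviour of powers go back to T.~Przymusi\'nski \cite{Prz}. For function spaces it was known that $C_p(X)$, with $X$ infinite, need not be homeomorphic to its square, see \cite{KM} and the references there. Our example separates $C_p(Z)$ from its square in a stronger way.

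\begin{corx}\label{cor:main}
The space $Z$ in Theorem~\ref{thm:square} can be chosen so that
\begin{enumerate}[label=(\roman*)]
\item $C_p(Z)\times C_p(Z)$ is not normal;
\item no closed subspace of $C_p(Z)$ can be mapped continuously onto the square $C_p(Z)\times C_p(Z)$;
\item $C_p(Z\times Y)$ is not Lindel\"of for any Tychonoff space $Y$ with at least two points.
\end{enumerate}
\end{corx}

Following C.~Correa, M.~C\'uth and J.~Somaglia \cite{CCS}, we use suitable models. If a subset of a Banach space countably supports the functionals induced by a projectional skeleton, then the canonical projection $P_M$ of a suitable model $M$ fixes those of its members which lie in $M$ and annihilates the others \cite[Lemma~18]{CCS}. This dichotomy is then followed along a continuous chain of models \cite[Proposition~23]{CCS}. Our space is a union of compact sets $K_m$ on which the same dichotomy holds: the canonical projection of $C(K_m)$ is the composition with a map $\rho_M\colon Z\to Z$ satisfying $\rho_M(z)\in\{0,z\}$. If $\rho_M$ were continuous on all of $Z$, every finite power of $C_p(Z)$ would be Lindel\"of. It is not, so we need a continuous substitute for $f\circ\rho_M$. A chain of models produces a Cantor set of candidates, and the topology of $Z$ is built so that each such Cantor set yields a continuous substitute. We arrange this only for maps into $\R^n$ with $n<\kappa$. The Borsuk--Ulam theorem then shows that certain maps into $\R^\kappa$ stay discontinuous, which gives \ref{it:nonlind} in Theorem~\ref{thm:main}.

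Two ingredients are borrowed from other papers. The general shape of $Z$ and the Bernstein-type selection in Lemma~\ref{l:partition} are modelled on \cite{OT} and \cite{Prz}. The use of elementary submodels to prove that a function space is Lindel\"of goes back to I.~Bandlow \cite{Ban}; see also W.~Kubi\'s \cite{Kub} for the associated projections. The examples of \cite{OT} are scattered, and the main new point here is the obstruction in Proposition~\ref{p:BU}, which requires positive dimension.

The paper is organized as follows. In Section~\ref{sec:prelim} we fix the notation and prove two elementary lemmas. In Section~\ref{sec:space} we define $Z$ and describe how suitable models act on it. Theorem~\ref{thm:main} and its consequences are proved in Section~\ref{sec:main}, and Section~\ref{sec:questions} lists some questions.

\section{Notation and Preliminaries}\label{sec:prelim}

We put $\N=\{1,2,\dots\}$. The Cantor set is denoted by $2^\omega$, the range of a sequence $s$ by $\ran s$, and the characteristic function of a set $W$ by $\ind_W$. We identify $C_p(Z)^\lambda$ with the space $C_p(Z,\R^\lambda)$ of continuous maps into $\R^\lambda$, equipped with the pointwise topology.

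From now on $\kappa$ is fixed, $2\leq\kappa\leq\omega$, and $E:=[-1,1]^\kappa$. Adding zero coordinates, we regard $E$ and all the spaces $\R^n$ as sets of bounded real sequences. On bounded sequences we use the norm
\[
|a|:=\sum_{i\in\omega}2^{-i}|a_i|,
\]
which induces the usual topology on each $\R^n$ and the product topology on $E$. By $\Sp^n$ we denote the Euclidean unit sphere of $\R^{n+1}$. Thus $\Sp^n\subset E$ for $n<\kappa$. We put $e:=(1,0,0,\dots)$.

Let $\F$ be a family of maps on a set $Z$, each taking values in $E$ or in some $\R^n$. We write $\sigma(\F)$ for the weakest topology on $Z$ making all of them continuous; it need not be Hausdorff. A map on $Z$ is \emph{$\F$-continuous} if it is continuous with respect to $\sigma(\F)$. We shall repeatedly use that if all members of $\F'$ are $\F$-continuous, then every $\F'$-continuous map is $\F$-continuous.

\begin{lemma}\label{l:uniform}
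Let $K\subset Z$ be $\sigma(\F)$-compact, let $f$ be an $\F$-continuous map from $Z$ into $E$ or $\R^n$, and let $\varepsilon>0$. Then there are a finite set $\F_0\subset\F$ and $\delta>0$ such that for all $z\in K$ and $z'\in Z$,
\[
\big(\forall r\in\F_0\colon\ |r(z)-r(z')|<\delta\big)\ \Longrightarrow\ |f(z)-f(z')|<\varepsilon.
\]
\end{lemma}
\begin{proof}
For $w\in K$ choose a finite set $\F_w\subset\F$ and $\delta_w>0$ such that $|f(z)-f(w)|<\varepsilon/2$ whenever $z\in Z$ satisfies $|r(z)-r(w)|<2\delta_w$ for all $r\in\F_w$. Finitely many of the sets $\{z\colon |r(z)-r(w)|<\delta_w\text{ for all }r\in\F_w\}$ cover $K$. Let $\F_0$ be the union of the corresponding sets $\F_w$, and let $\delta$ be the least of the corresponding numbers $\delta_w$.
\end{proof}

\begin{defin}
A set $D\subset(2^\omega)^\omega$ is a \emph{disjoint Cantor family} if it is homeomorphic to $2^\omega$ and $\ran s\cap\ran s'=\emptyset$ for all distinct $s,s'\in D$.
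\end{defin}

The constant sequences form such a family. There are at most $\cc$ disjoint Cantor families, since they are closed subsets of a compact metrizable space.

\begin{lemma}\label{l:partition}
There exist disjoint Cantor families $D_\alpha$ and sequences $t_\alpha\in D_\alpha$, $\alpha<\cc$, such that
\begin{enumerate}
\item every disjoint Cantor family equals $D_\alpha$ for $\cc$ many $\alpha$;
\item the sets $S_\alpha:=\ran t_\alpha$ are pairwise disjoint;
\item the set $B:=2^\omega\setminus\bigcup_{\alpha<\cc}S_\alpha$ meets every non-empty clopen subset of $2^\omega$ in $\cc$ many points.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(D_\alpha)_{\alpha<\cc}$ and $(W_\alpha)_{\alpha<\cc}$ list the disjoint Cantor families and the non-empty clopen sets, each of them $\cc$ times. We choose recursively $t_\alpha\in D_\alpha$ and $y_\alpha\in W_\alpha$. At step $\alpha$ the set $Y:=\bigcup_{\beta<\alpha}(S_\beta\cup\{y_\beta\})$ has fewer than $\cc$ points, and each of them lies in the range of at most one member of $D_\alpha$. So we can pick $t_\alpha\in D_\alpha$ whose range misses $Y$, and then $y_\alpha\in W_\alpha\setminus(Y\cup S_\alpha)$. The points $y_\alpha$ are distinct and belong to $B$.
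\end{proof}

The objects given by Lemma~\ref{l:partition} are fixed for the rest of the paper. Besides Fodor's pressing down lemma and basic dimension theory \cite{Eng,HW}, the proof of Theorem~\ref{thm:main} uses two classical results.

\begin{thm}[Borsuk--Ulam, see {\cite[Theorem 2.1.1]{Mat}}]\label{t:BU}
For every continuous map $\varphi\colon\Sp^n\to\R^n$ there is $\theta\in\Sp^n$ with $\varphi(\theta)=\varphi(-\theta)$.
\end{thm}

\begin{thm}[Mycielski, see {\cite[Theorem 19.1]{Kec}}]\label{t:Myc}
Let $L$ be a non-empty Polish space without isolated points and let $R\subset L\times L$ be a dense $G_\delta$ set. Then $L$ contains a copy $\Sigma$ of $2^\omega$ such that $(p,p')\in R$ for all distinct $p,p'\in\Sigma$.
\end{thm}

\section{The space and its canonical projections}\label{sec:space}

We first define $Z$ as a set of functions from $2^\omega$ to $E$. We then equip it with a topology weaker than that of pointwise convergence. The last subsection contains the two facts about suitable models needed in Section~\ref{sec:main}.

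\subsection{The underlying set}

Let $1\leq n<\kappa$ and put $\psi_n(u):=\max\{-1,\min\{1,(n+1)u\}\}$ for $u\in\R$. For $0\leq i\leq n$ and $\theta=(\theta_0,\dots,\theta_n)\in\Sp^n$ define
\begin{align*}
a^n_{2i}(\theta)&:=\psi_n(\theta_i)\,\theta, & O^n_{2i}&:=\{\theta\in\Sp^n\colon\theta_i>\tfrac1{n+1}\},\\
a^n_{2i+1}(\theta)&:=-\psi_n(\theta_i)\,\theta, & O^n_{2i+1}&:=\{\theta\in\Sp^n\colon\theta_i<-\tfrac1{n+1}\}.
\end{align*}
Every point of $\Sp^n$ has a coordinate of modulus at least $(n+1)^{-1/2}$, so the open sets $O^n_l$, $0\leq l\leq 2n+1$, cover $\Sp^n$. None of them contains two antipodal points. The maps $a^n_l\colon\Sp^n\to E$ are Lipschitz, and
\begin{equation}\label{eq:a}
a^n_l(-\theta)=a^n_l(\theta)\ \text{ for }\theta\in\Sp^n,\qquad a^n_l(\theta)=\theta\ \text{ for }\theta\in O^n_l.
\end{equation}

Given a tuple $W=(W_0,\dots,W_{2n+1})$ of pairwise disjoint, possibly empty, clopen subsets of $2^\omega$, put
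\[
Q(n,W):=\Big\{\sum_{l=0}^{2n+1}\ind_{W_l}\,a^n_l(\theta)\colon\theta\in\Sp^n\Big\}\subset E^{2^\omega}.
\]
Let $Z_0$ be the union of these countably many sets, over all $1\leq n<\kappa$ and all $W$. Every member of $Z_0$ is a continuous function on $2^\omega$. Since $a^1_0(e)=e$, we have $\ind_Ve\in Z_0$ for every clopen set $V$; in particular $0\in Z_0$. Now put
\[
z_y:=\ind_{\{y\}}e\quad(y\in B),\qquad A:=\{0\}\cup\{z_y\colon y\in B\},\qquad Z:=Z_0\cup A.
\]
Note that $Z$ has cardinality $\cc$ and that
\begin{equation}\label{eq:cont}
\text{every $z\in Z$ is continuous at every point of $2^\omega\setminus B$.}
\end{equation}

For $x\in2^\omega$ let $\pi_x\colon Z\to E$ be the evaluation $\pi_x(z):=z(x)$, and let $\tau_p:=\sigma(\{\pi_x\colon x\in2^\omega\})$ be the pointwise topology. In this topology $A$ is the one-point compactification of the discrete set $\{z_y\colon y\in B\}$. The set $Z_0$ is $\tau_p$-dense in $Z$, because $\ind_Ve\to z_y$ as the clopen neighbourhood $V$ of $y$ shrinks to $y$.

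Write $Z_0=\bigcup_{m\in\omega}Q_m$, where $0\in Q_0\subset Q_1\subset\cdots$ and each $Q_m$ is a finite union of sets of the form $Q(n,W)$. Each $Q_m$ is a compact subset of a finite-dimensional space of functions, hence metrizable. The sets
\[
K_m:=Q_m\cup A,\qquad m\in\omega,
\]
are $\tau_p$-compact, increasing, and cover $Z$.

For a map $f$ defined on $Z$ or on some $K_m$ we put
\[
\supp f:=\{y\in B\colon f(z_y)\neq f(0)\}.
\]
If $f$ is $\tau_p$-continuous with values in a metric space, then $\supp f$ is countable.

\subsection{The topology}

A subset of $(\R^n)^Z$ is \emph{basic} if it has the form $\{f\colon f(z)\in J_z\text{ for all }z\in F\}$, where $F\subset Z$ is finite and each $J_z\subset\R^n$ is an open box with rational vertices.

\begin{defin}
A \emph{task} is a triple $(n,\V,T)$, where $1\leq n<\kappa$, $\V$ is a countable family of basic subsets of $(\R^n)^Z$, and $T$ is a countable subset of $B$.
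\end{defin}

There are $\cc$ tasks. By Lemma~\ref{l:partition}(1), we can assign a task $(n_\alpha,\V_\alpha,T_\alpha)$ to each $\alpha<\cc$ in such a way that
\begin{equation}\label{eq:book}
\begin{gathered}
\text{for every disjoint Cantor family $D$ and every task $(n,\V,T)$ there are}\\
\text{$\cc$ many $\alpha$ with $D_\alpha=D$ and $(n_\alpha,\V_\alpha,T_\alpha)=(n,\V,T)$.}
\end{gathered}
\end{equation}

We define maps $g_\alpha\colon Z\to\R^{n_\alpha}$ by recursion on $\alpha<\cc$. Suppose that $g_\beta$ is defined for all $\beta<\alpha$ and put
\[
\G_\alpha:=\{\pi_y\colon y\in B\}\cup\{g_\beta\colon\beta<\alpha\}.
\]
Call a map $g\colon Z\to\R^{n_\alpha}$ a \emph{solution at $\alpha$} if
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $g$ is $(\G_\alpha\cup\{\pi_x\colon x\in S_\alpha\})$-continuous;
\item\label{S2} $\supp g\subset T_\alpha$;
\item\label{S3} $g\notin\bigcup\V_\alpha$.
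\end{enumerate}
If a solution at $\alpha$ exists, let $g_\alpha$ be one. Otherwise let $g_\alpha:=0$. In both cases $g_\alpha$ satisfies \ref{S1}. Finally, put
\[
\G:=\bigcup_{\alpha<\cc}\G_\alpha,\qquad\tau:=\sigma(\G).
\]
Unless another topology is specified, $Z$ carries the topology $\tau$.

\begin{lemma}\label{l:basic}
We have $\tau\subset\tau_p$, and the two topologies agree on each $K_m$. The space $Z$ is Tychonoff, $\sigma$-compact and separable, and $Z_0$ is dense in $Z$. If $\kappa$ is finite, then $\dim Z=\kappa-1$.
\end{lemma}
\begin{proof}
By \ref{S1} and induction, every $g_\alpha$ is $\tau_p$-continuous. Hence $\tau\subset\tau_p$.

The maps $\pi_y$, $y\in B$, separate the points of $Z$. Indeed, distinct members of $Z_0$ differ on the dense set $B$, and $z_y$ differs from $z_{y'}$ at $y$ when $y\neq y'$. A continuous function cannot agree with $z_y$ on $B$, since $B\setminus\{y\}$ is dense. So $\tau$ is Hausdorff, and being induced by maps into metric spaces, it is Tychonoff. It follows that $\tau=\tau_p$ on each $\tau_p$-compact set. Thus $Z$ is $\sigma$-compact. The set $Z_0$ is dense and is a countable union of metrizable compacta, so $Z$ is separable.

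Let $\kappa$ be finite. Each $Q(n,W)$ is a Lipschitz image of $\Sp^n$ in a finite-dimensional normed space. Hence its Hausdorff dimension, and so its covering dimension \cite[Chapter VII]{HW}, is at most $n\leq\kappa-1$. Moreover $\dim A=0$. As $Z$ is normal, the countable sum theorem gives $\dim Z\leq\kappa-1$. On the other hand, by \eqref{eq:a} the space $Z$ contains all constant functions with value in $O^{\kappa-1}_0$. So it contains a copy of $[0,1]^{\kappa-1}$, and $\dim Z\geq\kappa-1$.
\end{proof}

\subsection{Suitable models and the associated projections}

Fix a regular cardinal $\chi$ so large that $H(\chi)$ contains all the objects under consideration. By a \emph{suitable model} we mean a countable elementary submodel $M$ of $(H(\chi),\in)$ which has $\kappa$, $B$, $Z$ and the indexed families $(t_\alpha)$, $(z_y)$, $(Q_m)$, $(\pi_x)$, $(g_\alpha)$ among its elements.

We use only the standard properties of such models, see \cite{Dow}. Every countable subset of $H(\chi)$ is contained in a suitable model, and the union of a countable chain of suitable models is a suitable model. Objects definable from elements of $M$, in particular finite sequences of such elements, belong to $M$. Countable elements of $M$ are subsets of $M$. Since the members of $\G$ have countable supports, and since $\alpha$ is definable from any point of $S_\alpha$, we get
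\begin{equation}\label{eq:dich}
r\in\G\cap M\ \Longrightarrow\ \supp r\subset M,\qquad\quad \alpha\in\cc\setminus M\ \Longrightarrow\ S_\alpha\cap M=\emptyset.
\end{equation}

Define $\rho_M\colon Z\to Z$ by $\rho_M(z_y):=0$ for $y\in B\setminus M$, and $\rho_M(z):=z$ for all other $z$. Its restriction to $K_m$ is a continuous retraction. So $P_Mu:=u\circ\rho_M$ is a projection on the Banach space $C(K_m,\R^n)$, whose range consists of the maps $u$ with $\supp u\subset M$. It does not change the values at points of $K_m\cap M$. The first part of the next lemma therefore identifies $P_M$ as the canonical projection in the sense of \cite{CCS}.

\begin{lemma}\label{l:cover}
Let $M$ be a suitable model and $n\in\N$.
\begin{enumerate}
\item For each $m$, the range of $P_M$ is the norm closure of $C(K_m,\R^n)\cap M$.
\item Let $\U\in M$ be a family of basic subsets of $(\R^n)^Z$ covering $C(Z,\R^n)$. Then every $g\in C(Z,\R^n)$ with $\supp g\subset M$ belongs to $\bigcup(\U\cap M)$.
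\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $u\in C(K_m,\R^n)\cap M$, then $\supp u$ is a countable element of $M$, so $P_Mu=u$. Conversely, let $u\in C(K_m,\R^n)$ satisfy $\supp u\subset M$, and let $\varepsilon>0$. As $C(Q_m,\R^n)$ is separable and belongs to $M$, there is $v\in C(Q_m,\R^n)\cap M$ with $|v-u|<\varepsilon$ on $Q_m$. The set $F:=\{y\in B\colon|u(z_y)-u(0)|\geq\varepsilon\}$ is a finite subset of $M$. Extend $v$ to $K_m$ by putting $v(z_y):=v(0)$ for $y\in B\setminus F$, and by choosing $v(z_y)\in\mathbb Q^n$ within $\varepsilon$ of $u(z_y)$ for $y\in F$. The extension is continuous, belongs to $M$, and is within $2\varepsilon$ of $u$.

(2) Choose $U\in\U$ containing $g$. Since $U$ is basic, there are $m\in\omega$ and a rational $\varepsilon>0$ such that $U$ contains every $f\in(\R^n)^Z$ with $\sup_{K_m}|f-g|<2\varepsilon$. By (1), there is $v\in C(K_m,\R^n)\cap M$ with $\sup_{K_m}|v-g|<\varepsilon$. The set
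\[
N:=\{f\in(\R^n)^Z\colon\sup\nolimits_{K_m}|f-v|<\varepsilon\}
\]
belongs to $M$, and $g\in N\subset U$. By elementarity, $N$ is contained in some member of $\U\cap M$.
\end{proof}

The second fact says that a continuous map depends only on generators inside the model and on evaluations at points outside it.

\begin{lemma}\label{l:split}
Let $M$ be a suitable model and put
\[
\HH_M:=(\G\cap M)\cup\{\pi_x\colon x\in2^\omega\setminus M\}.
\]
Then $\tau\subset\sigma(\HH_M)\subset\tau_p$.
\end{lemma}
\begin{proof}
All members of $\HH_M$ are $\tau_p$-continuous, which gives the second inclusion. For $y\in B$ we have $\pi_y\in\HH_M$, whether or not $y\in M$. We show by induction that each $g_\alpha$ is $\HH_M$-continuous. If $\alpha\in M$, then $g_\alpha\in\HH_M$. If $\alpha\notin M$, then $\pi_x\in\HH_M$ for all $x\in S_\alpha$ by \eqref{eq:dich}, and the members of $\G_\alpha$ are $\HH_M$-continuous by the inductive hypothesis. Now apply \ref{S1}.
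\end{proof}

\section{Main results}\label{sec:main}

Subsection~\ref{ss:BU} deals with the $\kappa$-th power of $C_p(Z)$. Subsection~\ref{ss:codes} prepares the limit argument for the lower powers, and the proofs are completed in Subsection~\ref{ss:end}.

\subsection{The Borsuk--Ulam obstruction}\label{ss:BU}

The following proposition says that an omitted evaluation cannot be made continuous by adding fewer than $\kappa$ real functions.

\begin{prop}\label{p:BU}
Let $x\in2^\omega$, let $1\leq n<\kappa$, and let $g\colon Z\to\R^n$ be $\tau_p$-continuous. Put $\F:=\{g\}\cup\{\pi_y\colon y\in2^\omega\setminus\{x\}\}$. Then $\pi_x$ is not $\F$-continuous.
\end{prop}
\begin{proof}
Suppose that $\pi_x$ is $\F$-continuous. We write $a_l$ and $O_l$ for $a^n_l$ and $O^n_l$, and we put $\varepsilon:=\min\{|2\theta|\colon\theta\in\Sp^n\}>0$.

By recursion on $l=0,\dots,2n+1$ we choose clopen neighbourhoods $2^\omega=V_0\supset V_1\supset\cdots$ of $x$, finite sets $F_l\subset2^\omega\setminus\{x\}$, and numbers $\delta_0\geq\delta_1\geq\cdots>0$. Given $V_0,\dots,V_l$, define
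\[
h_l(\theta):=\sum_{j<l}\ind_{V_j\setminus V_{j+1}}\,a_j(\theta)+\ind_{V_l}\,a_l(\theta),\qquad\theta\in\Sp^n.
\]
Then $h_l\colon\Sp^n\to Z_0$ is $\tau_p$-continuous. So $h_l[\Sp^n]$ is compact in $\tau_p$, and hence in the weaker topology $\sigma(\F)$. We claim that there are $F_l$ and $\delta_l$ such that, whenever $\theta\in\Sp^n$ and $z\in Z$ agrees with $h_l(\theta)$ on $F_l$,
\begin{align}
|g(z)-g(h_l(\theta))|<\delta_l\ &\Longrightarrow\ |z(x)-a_l(\theta)|<\varepsilon,\label{eq:far}\\
z(x)=a_l(\theta)\ &\Longrightarrow\ |g(z)-g(h_l(\theta))|<\delta_l/2.\label{eq:near}
\end{align}
Indeed, $h_l(\theta)(x)=a_l(\theta)$. So Lemma~\ref{l:uniform}, applied to $\pi_x$, the family $\F$ and the set $h_l[\Sp^n]$, gives $F_l$ and $\delta_l$ satisfying \eqref{eq:far}. If $l>0$, we decrease $\delta_l$ so that $\delta_l\leq\delta_{l-1}$. Next we apply Lemma~\ref{l:uniform} to $g$, the family of all evaluations and the number $\delta_l/2$. Adding to $F_l$ the resulting finitely many points other than $x$, we get \eqref{eq:near}. To finish the step, choose a clopen set $V_{l+1}$ with $x\in V_{l+1}\subset V_l\setminus F_l$.

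For $j>l$ the functions $h_j(\theta)$ and $h_l(\theta)$ agree outside $V_{l+1}$. Together with \eqref{eq:a} this gives, for all $\theta\in\Sp^n$ and $l\leq j\leq 2n+1$,
\begin{equation}\label{eq:agree}
h_j(-\theta)=h_j(\theta)\qquad\text{and}\qquad h_j(\theta)|_{F_l}=h_l(\theta)|_{F_l}.
\end{equation}

Let $(\lambda_l)_{l\leq2n+1}$ be a continuous partition of unity on $\Sp^n$ such that $\lambda_l$ vanishes outside $O_l$. Define a continuous map $\varphi\colon\Sp^n\to\R^n$ by
\[
\varphi(\theta):=\sum_{l=0}^{2n+1}\lambda_l(\theta)\,g(h_l(\theta)).
\]
By Theorem~\ref{t:BU}, there is $\theta$ with $\varphi(\theta)=\varphi(-\theta)$. Let $i$ be the least index with $\theta\in O_i$, and let $j$ be the least index with $-\theta\in O_j$. Then $i\neq j$. Replacing $\theta$ by $-\theta$ if necessary, we may assume that $i<j$.

If $\lambda_l(\theta)>0$, then $\theta\in O_l$. Hence $l\geq i$ and $h_l(\theta)(x)=a_l(\theta)=\theta=a_i(\theta)$. By \eqref{eq:agree} and \eqref{eq:near}, we get $|g(h_l(\theta))-g(h_i(\theta))|<\delta_i/2$. Taking the convex combination, and arguing in the same way for $-\theta$ and $j$, we obtain
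\[
|\varphi(\theta)-g(h_i(\theta))|<\delta_i/2,\qquad|\varphi(-\theta)-g(h_j(-\theta))|<\delta_j/2\leq\delta_i/2.
\]
So $z:=h_j(-\theta)$ satisfies $|g(z)-g(h_i(\theta))|<\delta_i$. By \eqref{eq:agree}, $z$ agrees with $h_i(\theta)$ on $F_i$. Therefore \eqref{eq:far} yields $|z(x)-a_i(\theta)|<\varepsilon$. But $z(x)=a_j(-\theta)=-\theta$ and $a_i(\theta)=\theta$, which contradicts the definition of $\varepsilon$.
\end{proof}

\begin{prop}\label{p:discrete}
The set $\{\pi_y\colon y\in B\}$ is a closed discrete subset of $C_p(Z,\R^\kappa)$ of cardinality $\cc$.
\end{prop}
\begin{proof}
We first show that $\pi_x$ is not continuous on $Z$ when $x\in2^\omega\setminus B$. Let $\alpha$ be the unique index with $x\in S_\alpha$, and put $\F:=\{g_\alpha\}\cup\{\pi_y\colon y\in 2^\omega\setminus\{x\}\}$. This family contains $g_\alpha$, the evaluations at all points of $B$, and the evaluations at all points of $S_\beta$ for $\beta\neq\alpha$. By \ref{S1} and induction on $\beta$, every $g_\beta$ is $\F$-continuous. Thus $\tau\subset\sigma(\F)$, and Proposition~\ref{p:BU} shows that $\pi_x$ is not $\tau$-continuous.

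The maps $\pi_y$, $y\in B$, are continuous. They are pairwise distinct, because $\pi_y(z_y)=e$ and $\pi_y(z_{y'})=0$ for $y'\neq y$. Suppose that they have an accumulation point $v\in C_p(Z,\R^\kappa)$. Then $\pi_y\to v$ along some non-principal ultrafilter on $B$. Let $x\in2^\omega$ be the limit of this ultrafilter. We have
\[
v(h)=h(x)\ \text{ for }h\in Z_0,\qquad v(z_y)=0\ \text{ for }y\in B.
\]
If $x\notin B$, this says that $v=\pi_x$, which is not continuous. If $x\in B$, then the continuous maps $v$ and $\pi_x$ agree on the dense set $Z_0$ but differ at $z_x$. Both cases are impossible.
\end{proof}

\subsection{Moduli of continuity along a chain of models}\label{ss:codes}

We record the continuity of a map by a point of a completely metrizable space, so that it can be passed to limits.

\begin{defin}
A \emph{code} is a point $p=(r,s,b)$ of the completely metrizable space
\[
\Lambda:=\G^\omega\times(2^\omega)^\omega\times\N^\omega,
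\]
where $\G$ and $\N$ are discrete. For $z,z'\in Z$ we put
\[
d_p(z,z'):=\sum_{k\in\omega}2^{-k}\min\big\{1,\ |r_k(z)-r_k(z')|+|z(s_k)-z'(s_k)|\big\}.
\]
A map $f\colon Z\to\R^n$ \emph{obeys} $p$ if for all $m\in\omega$, $z\in K_m$ and $z'\in Z$ we have $|f(z)|\leq b_m$ and
\[
d_p(z,z')<1/b_m\ \Longrightarrow\ |f(z)-f(z')|\leq2^{-m}.
\]
\end{defin}

\begin{lemma}\label{l:codes}
Let $n\in\N$.
\begin{enumerate}
\item\label{c:exist} If $M$ is a suitable model, then every $f\in C(Z,\R^n)$ obeys a code $(r,s,b)$ with $\ran r\subset M$ and $\ran s\cap M=\emptyset$.
\item\label{c:cont} If $f\colon Z\to\R^n$ obeys $p=(r,s,b)$, then $f$ is $(\ran r\cup\{\pi_x\colon x\in\ran s\})$-continuous. If in addition $\ran s\cap B=\emptyset$, then $\supp f\subset\bigcup_k\supp r_k$.
\item\label{c:limit} Let $p^j\to p=(r,s,b)$ in $\Lambda$, where $\ran s\cap B=\emptyset$, and let $f_j\colon Z\to\R^n$ obey $p^j$ for each $j\in\omega$. Then the sequence $(f_j)$ has a cluster point in $(\R^n)^Z$ which obeys $p$.
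\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{c:exist} By Lemma~\ref{l:split}, $f$ is $\HH_M$-continuous and each $K_m$ is $\sigma(\HH_M)$-compact. Let $\F_m\subset\HH_M$ and $\delta_m\in(0,1)$ be given by Lemma~\ref{l:uniform} for $K_m$ and $\varepsilon=2^{-m}$. The sets $\G\cap M$ and $2^\omega\setminus M$ are non-empty. So we can choose $r\in(\G\cap M)^\omega$ and $s\in(2^\omega\setminus M)^\omega$ such that for every $m$ there is $k_m$ with $\F_m\subset\{r_k,\pi_{s_k}\colon k\leq k_m\}$. It remains to take $b_m\in\N$ larger than both $\max_{K_m}|f|$ and $2^{k_m}/\delta_m$.

\eqref{c:cont} Fix $z\in Z$. The function $d_p(z,\cdot)$ is continuous in the indicated topology, as the sum of a uniformly convergent series. Since $z\in K_m$ for all large $m$, the map $f$ is continuous at $z$. Now assume that $\ran s\cap B=\emptyset$ and let $y\in B\setminus\bigcup_k\supp r_k$. Then $d_p(0,z_y)=0$, so $|f(0)-f(z_y)|\leq2^{-m}$ for every $m$. Hence $y\notin\supp f$.

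\eqref{c:limit} Write $p^j=(r^j,s^j,b^j)$. For each $k$ we have $r^j_k=r_k$ and $b^j_k=b_k$ for all large $j$, and $s^j_k\to s_k\notin B$. By \eqref{eq:cont}, it follows that $d_{p^j}(z,z')\to d_p(z,z')$ for all $z,z'\in Z$.

If $z\in K_m$, then $|f_j(z)|\leq b_m$ for all large $j$. So $(f_j)$ is pointwise bounded and has a cluster point $f$ by Tychonoff's theorem. Moreover $|f|\leq b_m$ on $K_m$. Finally, let $z\in K_m$ and $z'\in Z$ satisfy $d_p(z,z')<1/b_m$. For all large $j$ we have $d_{p^j}(z,z')<1/b^j_m$, and so $|f_j(z)-f_j(z')|\leq2^{-m}$. The same inequality then holds for $f$.
\end{proof}

\begin{lemma}\label{l:perfect}
Let $(M_\xi)_{\xi<\omega_1}$ be an increasing chain of suitable models such that $M_\xi=\bigcup_{\eta<\xi}M_\eta$ for limit $\xi$. Let $p^\xi=(r^\xi,s^\xi,b^\xi)$, $\xi<\omega_1$, be codes with
\[
\ran r^\xi\subset M_\xi\qquad\text{and}\qquad\ran s^\xi\subset M_{\xi+1}\setminus M_\xi.
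\]
Then there exist $\gamma<\omega_1$ and $\Sigma\subset\Lambda$ such that
\begin{enumerate}[label=(\alph*)]
\item\label{P:a} $\ran r\subset M_\gamma$ for every $(r,s,b)\in\Sigma$;
\item\label{P:b} $\Sigma$ is contained in the closure of $\{p^\xi\colon\gamma\leq\xi<\omega_1\}$;
\item\label{P:c} $\{s\colon(r,s,b)\in\Sigma\}$ is a disjoint Cantor family.
\end{enumerate}
\end{lemma}
\begin{proof}
The sets $\ran s^\xi$ are pairwise disjoint; in particular the codes $p^\xi$ are distinct. For a code $p=(r,s,b)$ and $k\in\omega$, let $p[k]$ be the finite sequence $(r_i,s_i|_k,b_i)_{i<k}$. The sets $\{q\in\Lambda\colon q[k]=p[k]\}$, $k\in\omega$, form a neighbourhood base at $p$. Note that $p^\xi[k]\in M_\xi$ for all $\xi$ and $k$.

Call $\xi$ \emph{good} if the set $\{\eta<\omega_1\colon p^\eta[k]=p^\xi[k]\}$ is stationary for every $k$. We claim that the ordinals which are not good form a non-stationary set. Otherwise, there are $k\in\omega$ and a stationary set of limit ordinals $\xi$ for which the condition fails at $k$. For each such $\xi$ there is $\zeta<\xi$ with $p^\xi[k]\in M_\zeta$. By Fodor's lemma, the same $\zeta$ works on a stationary subset. Since $M_\zeta$ is countable, $p^\xi[k]$ is constant on a further stationary subset. The condition then holds at $k$ for the members of this last set, a contradiction.

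Consequently, if $\xi$ is good, every neighbourhood of $p^\xi$ contains $p^\eta$ for uncountably many good $\eta$. Closing off in $\omega$ steps, we find a non-empty countable set $I$ of good ordinals such that $\{p^\xi\colon\xi\in I\}$ has no isolated points. Its closure $L$ in $\Lambda$ is a Polish space without isolated points. Take $\gamma<\omega_1$ above all members of $I$. The codes satisfying the requirements in \ref{P:a} and \ref{P:b} form a closed set, which contains $p^\xi$ for every $\xi\in I$. Hence \ref{P:a} and \ref{P:b} hold for every $\Sigma\subset L$.

The set
\[
R:=\big\{\big((r,s,b),(r',s',b')\big)\in L\times L\colon s_i\neq s'_j\text{ for all }i,j\in\omega\big\}
\]
is $G_\delta$ in $L\times L$. It is dense, because it contains $(p^\xi,p^\eta)$ for all distinct $\xi,\eta\in I$. Let $\Sigma\subset L$ be given by Theorem~\ref{t:Myc}. Distinct members of $\Sigma$ have second coordinates with disjoint ranges. In particular the map $(r,s,b)\mapsto s$ is injective on the compact set $\Sigma$, so it is a homeomorphism onto its image. This proves \ref{P:c}.
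\end{proof}

\subsection{The Lindel\"of property and proofs of the main theorems}\label{ss:end}

\begin{prop}\label{p:lindelof}
If $1\leq n<\kappa$, then $C_p(Z,\R^n)$ is Lindel\"of.
\end{prop}
\begin{proof}
Suppose not. Then there is a family $\U$ of basic subsets of $(\R^n)^Z$ which covers $C(Z,\R^n)$, while none of its countable subfamilies does.

We construct a chain of suitable models $(M_\xi)_{\xi<\omega_1}$, starting with $\U\in M_0$ and taking unions at limit steps. Given $M_\xi$, choose
\[
f_\xi\in C(Z,\R^n)\setminus\bigcup(\U\cap M_\xi).
\]
By Lemma~\ref{l:codes}\eqref{c:exist}, $f_\xi$ obeys a code $p^\xi=(r^\xi,s^\xi,b^\xi)$ with $\ran r^\xi\subset M_\xi$ and $\ran s^\xi\cap M_\xi=\emptyset$. Let $M_{\xi+1}$ be a suitable model containing $M_\xi\cup\ran s^\xi$.

Take $\gamma$ and $\Sigma$ from Lemma~\ref{l:perfect}, and put $M:=M_\gamma$ and $D:=\{s\colon(r,s,b)\in\Sigma\}$. The set $\G\cap M$ is countable and $\cc$ has uncountable cofinality, so $\G\cap M\subset\G_\alpha$ for all sufficiently large $\alpha<\cc$. By \eqref{eq:book}, we can choose such an $\alpha$ with
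\[
D_\alpha=D\qquad\text{and}\qquad(n_\alpha,\V_\alpha,T_\alpha)=(n,\ \U\cap M,\ B\cap M).
\]

We claim that there is a solution at $\alpha$. Since $t_\alpha\in D$, there is a code $p\in\Sigma$ of the form $p=(r,t_\alpha,b)$. By Lemma~\ref{l:perfect}, we have $\ran r\subset\G\cap M\subset\G_\alpha$, and there are ordinals $\xi_j\geq\gamma$, $j\in\omega$, with $p^{\xi_j}\to p$. The range $S_\alpha$ of $t_\alpha$ misses $B$. So Lemma~\ref{l:codes}\eqref{c:limit} gives a cluster point $g\in(\R^n)^Z$ of $(f_{\xi_j})_{j\in\omega}$ which obeys $p$. By Lemma~\ref{l:codes}\eqref{c:cont}, $g$ satisfies \ref{S1}. The same lemma and \eqref{eq:dich} give
\[
\supp g\subset\bigcup_{k\in\omega}\supp r_k\subset B\cap M,
\]
which is \ref{S2}. Finally, $M\subset M_{\xi_j}$ for every $j$, so no $f_{\xi_j}$ belongs to the open set $\bigcup(\U\cap M)$. Hence neither does $g$. This is \ref{S3}, and the claim is proved.

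It follows that $g_\alpha$ was chosen to be a solution at $\alpha$. Thus $\supp g_\alpha\subset M$ and $g_\alpha\notin\bigcup(\U\cap M)$. But $g_\alpha\in C(Z,\R^n)$ by the definition of $\tau$. This contradicts Lemma~\ref{l:cover}(2).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:square} and~\ref{thm:main}]
By Lemma~\ref{l:basic}, $Z$ is a separable $\sigma$-compact Tychonoff space satisfying \ref{it:dim}. Property \ref{it:lind} is Proposition~\ref{p:lindelof}, and property \ref{it:nonlind} is Proposition~\ref{p:discrete}. This proves Theorem~\ref{thm:main}. Closed discrete subsets of a Lindel\"of space are countable, so the case $\kappa=2$ gives Theorem~\ref{thm:square}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $Z$ be the space constructed for $\kappa=2$.

(i) The square of $C_p(Z)$ is homeomorphic to $C_p(Z\oplus Z)$. By a theorem of E.~Reznichenko \cite{Rez90} (see also \cite[Section I.5]{Ark92}), every normal space of the form $C_p(X)$ is collectionwise normal. So if the square were normal, the set from Proposition~\ref{p:discrete} would yield uncountably many pairwise disjoint non-empty open sets. This is impossible in a dense subspace of a power of $\R$.

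(ii) The Lindel\"of property passes to closed subspaces and to continuous images.

(iii) Choose distinct $y_0,y_1\in Y$ and $u\in C(Y)$ with $u(y_0)=0$ and $u(y_1)=1$. The map $f\mapsto(f(\cdot,y_0),f(\cdot,y_1))$ from $C_p(Z\times Y)$ to $C_p(Z)\times C_p(Z)$ is continuous. It is onto, since it sends $(z,y)\mapsto(1-u(y))f_0(z)+u(y)f_1(z)$ to $(f_0,f_1)$. Hence $C_p(Z\times Y)$ is not Lindel\"of.
\end{proof}

\section{Open problems and remarks}\label{sec:questions}

\begin{remark}
In Theorem~\ref{thm:square}, ``$\sigma$-compact'' cannot be replaced by ``compact'' within ZFC. Indeed, under $\mathrm{MA}(\omega_1)$ every separable compact space $K$ with Lindel\"of $C_p(K)$ is metrizable, see \cite{OR} and \cite{Rez26}. In that case $C_p(K)^\omega$ has a countable network.
\end{remark}

To separate the $n$-th power from the next one we used a space of dimension $n$. For $n=1$ this is optimal by \cite{Ok11}. We do not know whether it is optimal for larger $n$.

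\begin{question}
Let $n\geq2$. Is there a Tychonoff space $X$ with $\dim X<n$ such that $C_p(X)^n$ is Lindel\"of and $C_p(X)^{n+1}$ is not?
\end{question}

The projections in Section~\ref{sec:space} come from the compact set $A$, which has uncountable character at $0$. This suggests one more question.

\begin{question}
Is there, in ZFC, a first countable Tychonoff space $X$ such that $C_p(X)$ is Lindel\"of and $C_p(X)\times C_p(X)$ is not?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ark78} A.~V. Arhangel'skii, \emph{Structure and classification of topological spaces and cardinal invariants}, Uspekhi Mat. Nauk 33 (1978), no.~6, 29--84.

\bibitem{Ark90} A.~V. Arhangel'skii, \emph{Problems in $C_p$-theory}, in Open Problems in Topology (J. van Mill and G.~M. Reed, eds.), North-Holland, Amsterdam, 1990, 601--615.

\bibitem{Ark92} A.~V. Arhangel'skii, \emph{Topological Function Spaces}, Kluwer, Dordrecht, 1992.

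\bibitem{Ban} I. Bandlow, \emph{On function spaces of Corson-compact spaces}, Comment. Math. Univ. Carolin. 35 (1994), 347--356.

\bibitem{CCS} C. Correa, M. C\'uth and J. Somaglia, \emph{Characterizations of weakly $\mathcal K$-analytic and Va\v{s}\'ak spaces using projectional skeletons and separable PRI}, arXiv preprint, October 2021.

\bibitem{Dow} A. Dow, \emph{An introduction to applications of elementary submodels to topology}, Topology Proc. 13 (1988), 17--72.

\bibitem{Eng} R. Engelking, \emph{General Topology}, Heldermann, Berlin, 1989.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, Princeton, 1941.

\bibitem{Kec} A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, New York, 1995.

\bibitem{KM} M. Krupski and W. Marciszewski, \emph{A metrizable $X$ with $C_p(X)$ not homeomorphic to $C_p(X)\times C_p(X)$}, arXiv:1503.04229.

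\bibitem{Kub} W. Kubi\'s, \emph{Banach spaces with projectional skeletons}, J. Math. Anal. Appl. 350 (2009), 758--776.

\bibitem{Mat} J. Matou\v{s}ek, \emph{Using the Borsuk--Ulam Theorem}, Springer, Berlin, 2003.

\bibitem{Ok11} O. Okunev, \emph{The Lindel\"of number of $C_p(X)\times C_p(X)$ for strongly zero-dimensional $X$}, Cent. Eur. J. Math. 9 (2011), 978--983.

\bibitem{OR} O. Okunev and E. Reznichenko, \emph{A note on surlindel\"of spaces}, Topology Proc. 31 (2007), 667--675.

\bibitem{OT} O. Okunev and K. Tamano, \emph{Lindel\"of powers and products of function spaces}, Proc. Amer. Math. Soc. 124 (1996), 2905--2916.

\bibitem{Pearl} E. Pearl (ed.), \emph{Problems from Topology Proceedings}, 2003, arXiv:math/0312456.

\bibitem{Prz} T.~C. Przymusi\'nski, \emph{Normality and paracompactness in finite and countable Cartesian products}, Fund. Math. 105 (1980), 87--104.

\bibitem{Rez90} E. Reznichenko, \emph{Normality and collective normality of function spaces}, Vestnik Moskov. Univ. Ser. I Mat. Mekh. (1990), no.~6, 56--58.

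\bibitem{Rez26} E. Reznichenko, \emph{Hereditarily Lindel\"of and hereditarily separable subspaces of function spaces}, 2026, arXiv:2611.04911.

\end{thebibliography}

\end{document}
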